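# Collective proposals break the $n^{5/2}$ barrier for cold-start log-concave sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known bound for sampling a near-isotropic log-concave distribution on $\mathbb R^n$ from a cold start is $\tilde O(n^{5/2})$ evaluation queries, and it has been suggested that this might be optimal. We show that $\tilde O(n^{15/7})$ queries suffice. For symmetric distributions $\tilde O(n^2)$ queries suffice, which matches the best bound from a warm start. The method is a nonlinear Markov chain whose proposal depends on its own law, implemented with three interacting particles.

## 1. Introduction

Let $n\ge2$, let $V:\mathbb R^n\to\mathbb R\cup\{+\infty\}$ be convex, and let $\mu\propto e^{-V}$ be a probability measure. A query returns $V(x)$. For the uniform measure on a convex body, this is a membership query. We use the usual near-isotropic normalization: for a fixed known constant $\Lambda\geq 1$,

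$$V\le \inf V+10n\ \text{ on the unit ball},\qquad \mathbb E_\mu XX^{\mathsf T}\preceq\Lambda I. \tag{A}$$

Every isotropic log-concave measure satisfies (A) after a constant dilation [LoV, Theorem 5.14]. The *cold-start* problem is to sample $\mu$ within total variation distance $\varepsilon\le1/2$, given no initial sample.

Put $\ell=\log(n/\varepsilon)$. The notation $\tilde O$ hides powers of $\ell$, and the constants $c,C$ depend only on $\Lambda$. We use exact real arithmetic.

**Previous results.** From a warm start, $\tilde O(n^2)$ queries suffice [KV2], and this is conjectured to be optimal (see [KV3]). Vempala [V] proved a nearly quadratic lower bound for sampling general convex bodies. The successive cold-start bounds are as follows.

| Source | Queries |
|---|---|
| Cousins–Vempala [CV], convex bodies | $\tilde O(n^3)$ |
| Kook–Vempala [KV1] | $\tilde O(n^{11/4})$ |
| Kook–Vempala [KV3], September 2026 | $\tilde O(n^{5/2})$ |

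The initialization of Liu, Peng, Stepin and Tang [LPST] also has an $n^{5/2}$ term. The exponent $5/2$ is tight for the idealized Speedy walk [LeV]. For this reason, Kook and Vempala write that "it is conceivable that $n^{2.5}$ is the best possible complexity for cold-start sampling" [KV3].

**New results.** We show that it is not.

**Theorem 1.** *Under (A), one can sample $\mu$ within total variation distance $\varepsilon$ using $\tilde O(n^{15/7})$ queries.*

**Theorem 2.** *Suppose also that $V$ is even or, more generally, invariant under a group of orthogonal maps whose only common fixed point is $0$. Then $\tilde O(n^2)$ queries suffice.*

Both algorithms run in polynomial time. Theorem 2 closes the gap between the cold-start and warm-start bounds for symmetric targets. For general targets we reduce the gap from $n^{1/2}$ to $n^{1/7}$, but do not close it. Our guarantees are in total variation, whereas [KV3] also controls Rényi divergences.

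**Method.** Clarté, Diez and Feydy [CDF] let the proposal of a Markov chain depend on the chain's current law. They prove convergence of this nonlinear chain and simulate it with interacting particles. We apply their idea to the proximal sampler [LST].

We first show that, after polylogarithmically many steps, the error of the proximal sampler is mostly a *translation*. A proposal that subtracts the mean of the current law therefore converges in polylogarithmically many steps (Theorem 3). For symmetric targets this mean is zero, which gives Theorem 2.

In general the mean must be estimated from other particles, and a large population is too expensive. We use one companion particle to estimate it. A third particle, correlated with the Gaussian noise of the proposal, cancels the leading error of this estimate. Making an estimator's noise Gaussian is also central to [O], which uses a different construction for smooth potentials with gradient queries.

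## 2. Tools

Write $\gamma_s=N(0,sI)$, and let $Z,Z'$ denote independent standard Gaussian vectors. For a random vector, $\operatorname{Var}X=\mathbb E|X-\mathbb EX|^2$. We write $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, $C_P$ for the Poincaré constant, and $W_2$ for the quadratic Wasserstein distance. Couplings are chosen measurably in their parameters.

Let $\pi\propto e^{-U}$, with $U$ finite and convex, have mean $m$ and covariance $\Sigma\preceq MI$, where $M$ is a constant. Define

$$\pi_{y,s}(dx)\propto e^{-|x-y|^2/2s}\,\pi(dx).$$

This is the law of $X\sim\pi$ given $X+\sqrt sZ=y$. The *proximal sampler* with step $s$ is the $\pi$-reversible kernel $P$ that moves $x$ to a draw from $\pi_{x+\sqrt sZ,s}$.

We use four standard facts.

- **(F1)** A log-concave measure $\nu$ on $\mathbb R^n$ satisfies $C_P(\nu)\le C\log n\,\|\operatorname{Cov}\nu\|$ [K].
- **(F2)** The measures $\pi_{y,s}$ and $\gamma_s$ have Poincaré constant at most $s$. They are also *$s$-subgaussian*: $\mathbb Ee^{\lambda(\varphi-\mathbb E\varphi)}\le e^{s\lambda^2/2}$ for all 1-Lipschitz $\varphi$ (Bakry–Émery).
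- **(F3)** $\operatorname{Var}_\pi(Pf)\le(1+s/C_P(\pi))^{-2}\operatorname{Var}_\pi f$ [CCSW].
- **(F4)** Bessel's inequality gives $\|\operatorname{Cov}(X,Y)\|_F^2\le\operatorname{Var}X\cdot\|\operatorname{Cov}Y\|$. For a vector field $F$ and $F_s=F*\gamma_s$, it also gives
$$s\|\nabla F_s(x)\|_F^2+\tfrac{s^2}2\|\nabla^2F_s(x)\|_F^2\le\operatorname{Var}F(x+\sqrt sZ).$$

**Lemma 1 (coupling).** *Let $\delta=y-y'$. There is a coupling of $\pi_{y,s}$ and $\pi_{y',s}$ whose difference $\Delta$ satisfies*

$$|\Delta|\le|\delta|\ \text{ a.s.},\qquad \mathbb E|\Delta|^2+\mathbb E|\Delta-\delta|^2\le|\delta|^2 .$$

*Proof.* By approximation and weak compactness, we may assume that $U$ is smooth with bounded Hessian. Run the Langevin diffusions of the two measures from the same point with the same Brownian motion. Monotonicity of $\nabla U$ gives

$$\tfrac{d}{dt}|\Delta_t|^2\le\tfrac2s\big(\langle\Delta_t,\delta\rangle-|\Delta_t|^2\big).$$

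Hence $|\Delta_t|\le|\delta|$, and the right side has nonnegative integral over every interval $[0,t]$. A weak limit of the time-averaged joint laws is therefore a coupling with $|\Delta|\le|\delta|$ and $\mathbb E|\Delta|^2\le\mathbb E\langle\Delta,\delta\rangle$. The last inequality is equivalent to the second claim. ∎

The next lemma is a standard application of stochastic localization [E, KL].

**Lemma 2 (typical posteriors).** *Let $X\sim\pi$ and let $B$ be an independent Brownian motion. Let $a_t,A_t$ be the mean and covariance of $X$ given $tX+B_t$. Then*

$$\mathbb P(\|A_t\|>2M)\le ne^{-c/(\ell t)}.$$

*For $t\le c/\ell^2$, we also have*

$$\mathbb E\|A_t\|^4\le C,\qquad \mathbb E\|A_t-\Sigma\|_F^2\le C\ell nt,\qquad \mathbb E|a_t-m-\Sigma B_t|^2\le C\ell nt^2 .$$

*Proof.* The innovation $\tilde B_t=B_t+\int_0^t(X-a_r)\,dr$ is a Brownian motion, and

$$da_t=A_t\,d\tilde B_t,\qquad dA_t=\sum_k H_k\,d\tilde B_{t,k}-A_t^2\,dt.$$

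Here $H_k=\mathbb E_t[\bar x_k\bar x\bar x^{\mathsf T}]$, where $\mathbb E_t$ is posterior expectation and $\bar x=x-a_t$.

For a unit vector $\theta$, put $S=\mathbb E_t[\langle\theta,\bar x\rangle\bar x\bar x^{\mathsf T}]$. By Cauchy–Schwarz and (F1),

$$\theta^{\mathsf T}\sum_kH_k^2\,\theta=\|S\|_F^2=\mathbb E_t[\langle\theta,\bar x\rangle\,\bar x^{\mathsf T}S\bar x]\le C\sqrt\ell\,\|A_t\|^{3/2}\|S\|_F .$$

Thus $\sum_kH_k^2\preceq C\ell\|A_t\|^3I$.

Let $\mathcal M$ be the martingale part of $A$, stopped when $\|A\|$ reaches $2M$. At that time $\lambda_{\max}(\mathcal M)\ge M$. By Itô's formula, $e^{-C\ell\lambda^2t}\operatorname{tr}e^{\lambda\mathcal M_t}$ is a supermartingale. Optional stopping and optimization over $\lambda$ give the tail bound.

Since $A_t\preceq I/t$, the fourth-moment bound follows. Itô's isometry gives the bound on $A_t-\Sigma$. The last bound then follows from

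$$a_t-m-\Sigma B_t=\int_0^t(A_r-\Sigma)\,d\tilde B_r+\Sigma\int_0^t(X-a_r)\,dr.\qquad∎$$

**Lemma 3 (Gaussian replacement).** *Let $Y$ have a density, mean $a$, covariance $A$, and Poincaré constant at most $p$. For independent $Z$,*

$$W_2\big(\operatorname{law}(Y+Z),N(a,I+A)\big)\le p^{3/2}\sqrt n .$$

*Proof.* Assume $a=0$. By [CFP], $Y$ has a Stein kernel $\tau$ satisfying

$$\mathbb E\langle Y,\Phi(Y)\rangle=\mathbb E\langle\tau(Y),\nabla\Phi(Y)\rangle,\qquad \mathbb E\tau=A,\qquad \mathbb E\|\tau\|_F^2\le p\,\mathbb E|Y|^2\le p^2n.$$

Take an independent $\Gamma\sim N(0,A)$ and put $Y_\theta=Y\cos\theta+\Gamma\sin\theta$. The law of $Y_\theta+Z$ moves with velocity $v_\theta=\mathbb E[\partial_\theta Y_\theta\mid Y_\theta+Z]$. For a bounded vector field $\varphi$ and $\Phi=\varphi*\gamma_1$,

$$\mathbb E\langle v_\theta,\varphi(Y_\theta+Z)\rangle=-\sin\theta\cos\theta\ \mathbb E\langle\tau(Y)-A,\nabla\Phi(Y_\theta)\rangle .$$

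We may subtract $\mathbb E[\nabla\Phi(Y_\theta)\mid\Gamma]$ from the last factor. By the Poincaré inequality in $Y$ and (F4), the resulting matrix has mean square norm at most $2p\,\mathbb E|\varphi(Y_\theta+Z)|^2$.

Hence $\|v_\theta\|_{L^2}\le\sqrt{2p^3n}\,\sin\theta\cos\theta$. The distance in question is at most $\int_0^{\pi/2}\|v_\theta\|_{L^2}\,d\theta$. ∎

## 3. Proximal steps without a warm start

We first replace $V$ by a Lipschitz potential. Normalize $V(0)=0$. Then $V\ge-10n$ everywhere and $V\le10n$ on the unit ball. Put

$$f_x(r)=rV(x/r)+22n(r-1),\qquad U(x)=\inf_{r\ge1}f_x(r),\qquad \pi\propto e^{-U}.$$

**Lemma 4.** *The function $U$ is convex and $32n$-Lipschitz. Moreover:*

1. *$U\le V$ and $\int e^{-U}\le2\int e^{-V}$.*
2. *$\|\Sigma\|+|m|^2\le M$ for a constant $M=M(\Lambda)$.*
3. *$U(x)$ can be computed within $\alpha\le 1/2$ using $O(\log(n(1+|x|)/\alpha))$ queries.*

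*Proof.* The function $f_x(r)$ is jointly convex, so $U$ is convex. For $1\le r\le r'$, convexity and $V\ge-10n$ give

$$f_x(r')\le f_x(r)+22n(r'-r),\qquad f_x(r)\ge V(x/r)+12n(r-1). \tag{1}$$

We have $-10n\le U(x)\le f_x(1+|x|)\le10n+32n|x|$. A convex function with this growth is $32n$-Lipschitz.

*Part 1.* Taking $r=1$ gives $U\le V$. The first inequality in (1) gives $e^{-U(x)}\le22n\int_1^\infty e^{-f_x(r)}dr$. The second then gives

$$\frac{\int e^{-U}}{\int e^{-V}}\le22n\int_1^\infty r^ne^{-12n(r-1)}dr\le2.$$

*Part 2.* By Part 1, $\mu\le2\pi$. Thus $\pi(|\langle\theta,x\rangle|\le2\sqrt\Lambda)\ge3/8$ for every unit vector $\theta$. A one-dimensional log-concave density with variance $\sigma^2$ is at most $1/\sigma$ [LoV]. So this marginal of $\pi$ has $\sigma\le11\sqrt\Lambda$. By Chebyshev's inequality, its mean has absolute value at most $2\sqrt\Lambda+2\sigma$.

*Part 3.* By (1), the infimum may be restricted to $[1,5(1+|x|)]$. Use ternary search, discarding the left third when both tested values are infinite. By (1), the value at the right endpoint of the remaining interval exceeds $U(x)$ by at most $22n$ times the interval's length. ∎

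The next bound is essentially due to Gopi, Lee and Liu [GLL]. We include a proof, using the rejection step of [FYC], because our evaluations of $U$ are inexact.

**Lemma 5.** *For any $y$ and $s\ge1/2$, one can sample $\pi_{y,s}$ within total variation $\alpha\le1/2$ using $O(n^2sL^3)$ evaluations of $U$, where $L=\log(2ns/\alpha)$. Evaluation accuracy $e^{-CL}$ suffices.*

*Proof.* Run the proximal sampler for $\pi_{y,s}$ from $y$, with step $h=c/(n^2L)$. Its conditional laws are $\pi_{v,h'}$, where

$$h'=\frac{sh}{s+h},\qquad v=\frac{s(x+\sqrt hZ)+hy}{s+h}.$$

By Lemma 1, each step contracts $W_2$ by the factor $s/(s+h)$. The initial distance is at most $32ns+\sqrt{ns}$. After $O(sL/h)$ steps it is at most $\alpha\sqrt h$. The Gaussian noise of one more step then gives total variation at most $\alpha/2$.

To sample $\pi_{v,h'}$, draw $x,x'$ independently from $N(v,h'I)$. Put $D=U(x')-U(x)$ and accept $x$ with probability $\min(1,e^D/2)$. Since $D$ is symmetric, acceptance has probability at least $1/4$.

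Weighting by $e^D/2$ would give exactly $\pi_{v,h'}$. By Gaussian concentration, the truncation changes the accepted law by at most $C\,\mathbb E(e^D/2-1)_+\le Ce^{-c'/(n^2h)}$. Allow $CL$ attempts per step. With suitable constants, the errors from truncation, the attempt limit and inexact evaluation sum to at most $\alpha/2$. ∎

Call a draw from some $\pi_{y,s}$ with $1/2\le s\le\tilde O(1)$ an *oracle call*. In the algorithms below, all evaluation points have second moments polynomial in $n/\varepsilon$. We can therefore stop, with negligible probability, if one exceeds a large polynomial bound. Each oracle call then costs $\tilde O(n^2)$ queries, with any inverse-polynomial error.

A sample from $\pi$, accepted with probability $e^{U-V}$, has law $\mu$. By Lemma 4, $O(\ell)$ independent attempts suffice. After replacing $\varepsilon$ by $\varepsilon/(C\ell)$, it remains to sample $\pi$ with $\tilde O(n^{1/7})$ exact oracle calls for Theorem 1, and with $\tilde O(1)$ calls for Theorem 2.

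## 4. The mean-field chain

In this section $\pi$ is any measure as in Section 2, with covariance at most $2MI$. Fix

$$N=\lceil C_1\ell\rceil,\qquad \zeta=2^{-N},\qquad s=C_2\ell^6,\qquad J=N^2+1,$$

choosing first $C_1$ and then $C_2$ sufficiently large. The other constants in this section do not depend on them. From now on $P$ has step $s$.

**Theorem 3.** *Suppose $\pi$ is centered. Start at $x_0=0$ and run the nonlinear chain*

$$y_k=x_k-\mathbf 1_{\{N\mid k\}}\,\mathbb Ex_k+\sqrt s\,Z_k,\qquad x_{k+1}\sim\pi_{y_k,s}.$$

*Then the law of $x_J$ is within total variation distance $\varepsilon$ of $\pi$.*

For the analysis, we observe the proximal sampler after one unit of its Gaussian noise has been added. Put $\nu_y=\pi_{y,s}*\gamma_1$. Let $R$ be the kernel that moves $u$ to $y=u+\sqrt{s-1}\,Z$ and then to a draw from $\nu_y$. It preserves $\bar\pi=\pi*\gamma_1$.

Couple two $R$-chains $u_j,u_j^*$ by using the same $Z$ and the optimal transport map from $\nu_{y^*}$ to $\nu_y$. By Lemma 1, $\mathbb E|u_j-u_j^*|^2$ is nonincreasing.

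**Proposition 6.** *Suppose $u_0^*\sim\bar\pi$. Put $W^2=\mathbb E|u_0-u_0^*|^2$ and $g=R^N\mathrm{id}$. Then*

$$\mathbb E\operatorname{Var}(u_N-u_N^*\mid u_0,u_0^*)\le C\ell NW^2/\sqrt s+\zeta, \tag{2}$$

$$s\,\mathbb E\|\nabla g(u_0)\|_F^2\le C\ell W^2/\sqrt s+\zeta,\qquad \operatorname{Var}g(u_0^*)\le\zeta. \tag{3}$$

*Proof.* **Step 1: the transport map is nearly a translation.** We combine the remainder in the transport inequality with a Poincaré inequality, as in [EK, CE].

Fix $y,y^*$, put $\delta=y-y^*$, and let $T$ be the Brenier map from $\nu_{y^*}$ to $\nu_y$. The Hessian of $-\log\nu_y$ at $u$ is $I-\operatorname{Cov}(x\mid x+Z=u)$, where $x\sim\pi_{y,s}$. It lies between $I/(s+1)$ and $I$. Caffarelli's contraction theorem [Ca], applied in both directions, gives

$$(s+1)^{-1/2}I\preceq\nabla T\preceq(s+1)^{1/2}I.$$

Write $\nu_{y^*}=e^{-\Psi}$. Change of variables, convexity and integration by parts give

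$$\mathrm{KL}(\nu_y\|\nu_{y^*})=\int\big(\Psi\circ T-\Psi-\log\det\nabla T\big)d\nu_{y^*}\ge\int\operatorname{tr}(\nabla T-I-\log\nabla T)\,d\nu_{y^*}.$$

The left side is at most $\mathrm{KL}(\pi_{y,s}\|\pi_{y^*,s})\le|\delta|^2/2s$. Indeed, these measures form an exponential family with parameter $y/s$ and covariance at most $sI$. Since $t-1-\log t\ge(t-1)^2/(2\max(1,t))$, we obtain

$$\int\|\nabla T-I\|_F^2\,d\nu_{y^*}\le\frac{2|\delta|^2}{\sqrt s},\qquad \int|T-\mathrm{id}|^2\,d\nu_{y^*}\le|\delta|^2. \tag{4}$$

The second inequality comes from Lemma 1.

**Step 2: test functions.** Call $h:\mathbb R^n\to\mathbb R^n$ *regular* if it is 1-Lipschitz and

$$\|\nabla h(u)-\nabla h(u')\|_F\le|u-u'|/\sqrt{s-1}.$$

Let $p=C_P(\nu_{y^*})\ge1$. For regular $h$, the Poincaré inequality and (4) give

$$\operatorname{Var}_{\nu_{y^*}}(h\circ T-h)\le p\int\|(\nabla h\circ T)\nabla T-\nabla h\|_F^2\,d\nu_{y^*}\le\frac{Cp|\delta|^2}{\sqrt s}. \tag{5}$$

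The function $f(y)=\int h\,d\nu_y$ is 1-Lipschitz by Lemma 1. Differentiation and Gaussian integration by parts give

$$s\nabla f(y)=\operatorname{Cov}_{\nu_y}(h,\mathrm{id})-\int\nabla h\,d\nu_y.$$

The covariance terms at $y$ and $y^*$ differ by

$$\operatorname{Cov}_{\nu_{y^*}}(h\circ T-h,\,T)+\operatorname{Cov}_{\nu_{y^*}}(h,\,T-\mathrm{id}).$$

Both $T$ and $h$ have covariance at most $(s+1)I$ under $\nu_{y^*}$. We bound these two terms by (F4), using (5) for $h$ and for $\mathrm{id}$. The integral terms differ by at most $|\delta|/\sqrt{s-1}$ in Frobenius norm. Therefore

$$s\|\nabla f(y)-\nabla f(y^*)\|_F^2\le Cp|\delta|^2/\sqrt s. \tag{6}$$

The left sides of (5) and (6) are also always at most $Cns$. If $y^*\sim\pi*\gamma_s$, then Lemma 2 and (F1) give $p\le C\ell$ outside an event of probability $ne^{-cs/\ell}$. So, at every step of the coupling, both left sides have expectation at most

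$$C\ell W^2/\sqrt s+\zeta/(8N). \tag{7}$$

**Step 3: a martingale decomposition.** Define

$$g_0=\mathrm{id},\qquad f_j(y)=\int g_{j-1}\,d\nu_y,\qquad g_j=f_j*\gamma_{s-1}=R^j\mathrm{id}.$$

All these maps are 1-Lipschitz. Applying (F4) to $f_j(\cdot+u-u')-f_j$ shows that each $g_j$ is regular.

The Doob martingale of $u_N-u_N^*$ alternates between the values

$$g_{N-j}(u_j)-g_{N-j}(u_j^*)\quad\text{and}\quad f_{N-j}(y_j)-f_{N-j}(y_j^*).$$

Its Gaussian increments are controlled by the Gaussian Poincaré inequality and (6). Its other increments are controlled by (5). Each of the $2N$ increments thus has mean square at most (7), which proves (2).

Finally, $f_N(y)=\int P^{N-1}\mathrm{id}\,d\pi_{y,s}$ and $s\ge C_P(\pi)$. By (F3),

$$\operatorname{Var}f_N(y_0^*)\le Cn4^{-N}\le\zeta/8.$$

This bounds $\operatorname{Var}g(u_0^*)$ by Jensen's inequality, and $(s-1)\mathbb E\|\nabla g(u_0^*)\|_F^2$ by (F4). Since

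$$\nabla g(u_0)-\nabla g(u_0^*)=\mathbb E_Z[\nabla f_N(y_0)-\nabla f_N(y_0^*)],$$

the bound (7) now gives (3). ∎

**Proof of Theorem 3.** Put $\rho_0=\gamma_1$, and let $\rho_{k+1}$ be $\rho_kR^N$ translated to have mean zero. Thus $\rho_k$ is the law of $x_{kN}-\mathbb Ex_{kN}+Z$.

We first bound the Poincaré constant of $\rho_k$. By (F2),

$$\Big|\nabla_y\int\varphi\,d\pi_{y,s}\Big|^2=s^{-2}|\operatorname{Cov}_{\pi_{y,s}}(\varphi,\mathrm{id})|^2\le\int|\nabla\varphi|^2d\pi_{y,s}.$$

Gaussian kernels satisfy the same gradient bound. By the law of total variance, each $R$-step increases the Poincaré constant by at most $(s-1)+s+1=2s$. Hence $C_P(\rho_k)\le3sN^2$ for $k\le N$.

Let $e_k=W_2^2(\rho_k,\bar\pi)$, and start from an optimal coupling. Since $\bar\pi$ is centered, (2) and (3) give

$$\begin{aligned}e_{k+1}&\le\operatorname{Var}(u_N-u_N^*)\\&\le \frac{C\ell Ne_k}{\sqrt s}+3\zeta+2C_P(\rho_k)\,\mathbb E\|\nabla g(u_0)\|_F^2\\&\le\frac{C\ell N^2}{\sqrt s}\,e_k+CN^2\zeta\ \le\ \frac{e_k}2+CN^2\zeta .\end{aligned}$$

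As $e_0\le Cn$, we get $e_N\le\varepsilon^2$. So $\rho_N*\gamma_{s-1}$ is within total variation $\varepsilon$ of $\pi*\gamma_s$. The last oracle call maps these two laws to the law of $x_J$ and to $\pi$. ∎

**Proof of Theorem 2.** The potential $U$ inherits the symmetry of $V$, and so do the laws of the $x_k$. Hence $m=0$ and $\mathbb Ex_k=0$ for all $k$. The nonlinear chain is then the ordinary proximal sampler, and it uses $J=\tilde O(1)$ oracle calls. ∎

We also need that the sampler forgets a typical starting point.

**Corollary 7.** *Without any centering assumption,*

$$\mathbb E_{x\sim\pi}W_2^2(P^J(x,\cdot),\pi)\le Cn\zeta.$$

*Proof.* Let $u_0=x+Z$, and take $u_0^*\sim\bar\pi$ independently. Both chains are stationary. By (2) and the second bound in (3), each block of $N$ steps changes their mean square distance from $W^2$ to at most $W^2/2+5\zeta$. After $N$ blocks it is at most $Cn\zeta$.

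Complete the last proximal step using Lemma 1. Conditionally on $x$, the two outputs have laws $P^J(x,\cdot)$ and $\pi$. ∎

## 5. Three particles

Return to the measure $\pi$ of Section 3, and set

$$\eta=\frac{n^{-1/7}}{16J},\qquad \beta=\frac{5\eta}2.$$

For large $C_1$ we have $n\zeta\le\eta^2$, and Lemma 2 applies at $t=\beta^2$ with tail probability at most $\zeta$.

**One round, started at $x$.**

1. Draw $X_1,X_2$ independently from $P^J(x,\cdot)$. Draw $Z,Z'$.
2. Put $w=Z+\beta X_2$ and $\pi^w(dz)\propto e^{-|w-\beta z|^2/2}\pi(dz)$. Starting at $X_2$, run $J$ steps of the proximal sampler for $\pi^w$, with step $s$. Call the result $X_3$.
3. Form the collective proposal
$$Y=X_1-2\eta X_2-\eta X_3+Z+Z'.$$
4. Output $x^+\sim\pi_{Y,2}$.

In step 2, the conditional law given the noisy point $y$ is $\pi_{v,s'}$, where

$$1/s'=1/s+\beta^2,\qquad v=s'(y/s+\beta w). \tag{8}$$

A round therefore uses $3J+1$ oracle calls. Note that $v$ is a convex combination of $y$ and $w/\beta$.

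We show that a round contracts distances at rate $\eta$, while its noise distorts the target only at order $\eta^3$.

**Lemma 8 (contraction).** *Rounds started at any $x,x^*$ can be coupled as follows. With $\delta=x-x^*$ and $d=Y-Y^*$, there is a number $D\ge0$ such that*

$$\mathbb E|d|^2\le(1-\eta)|\delta|^2-D/2,\qquad \mathbb E|d-\delta|^2\le2JD+18\eta^2|\delta|^2.$$

*Proof.* Use the same Gaussians in both rounds, and use Lemma 1 at every oracle call. Put $\delta_i=X_i-X_i^*$. Then $|\delta_1|,|\delta_2|\le|\delta|$. By (8) and induction, $|\delta_3|\le|\delta_2|$.

Let $D=|\delta|^2-\mathbb E|\delta_1|^2$. Summing the second inequality of Lemma 1 over $J$ steps and applying Cauchy–Schwarz gives $\mathbb E|\delta_1-\delta|^2\le JD$. Since $d=\delta_1-2\eta\delta_2-\eta\delta_3$, the second claim follows.

The vectors $\delta_1,\delta_2$ are independent and identically distributed. Hence

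$$\mathbb E\langle\delta_1,\delta_2\rangle=\mathbb E|\delta_1|^2-\operatorname{Var}\delta_1\ge|\delta|^2-2JD.$$

Expanding the square gives

$$\mathbb E|d|^2\le|\delta|^2-D-4\eta(|\delta|^2-2JD)+(2\eta+9\eta^2)|\delta|^2.$$

The first claim follows because $8\eta J\le1/2$ and $9\eta\le1$. ∎

Let $\kappa(x)$ be the law of $Y$ in a round started at $x$.

**Lemma 9 (noise cancellation).** *There is a probability measure $q$ with mean $(1-3\eta)m$ such that*

$$\mathbb E_{x\sim\pi}W_2^2(\kappa(x),q)\le C\eta^2,\qquad W_2^2(q,\pi*\gamma_2)\le C(\eta^2+\ell^3\eta^6n).$$

*Proof.* Take independent $\bar X_1,\bar X_2\sim\pi$ and put $\bar w=Z+\beta\bar X_2$. Given these variables, draw a fresh $\bar X_3\sim\pi^{\bar w}$. Let $q$ be the law of $\bar X_1+G$, where

$$G=Z+Z'-2\eta\bar X_2-\eta\bar X_3.$$

The measure $\pi^{\bar w}$ is the law of $\bar X_2$ given $\bar w$. Thus $\bar X_3\sim\pi$, and $q$ has the stated mean.

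*First bound.* By Corollary 7, we can couple $X_1,X_2$ with $\bar X_1,\bar X_2$, chosen independent of $x$, at mean square cost $Cn\zeta$. Run step 2 from $\bar X_2$ with the same $Z$. As in Lemma 8, this gives $\tilde X_3$ with $|\tilde X_3-X_3|\le|\bar X_2-X_2|$.

Now condition on $\bar w$. If $\|\operatorname{Cov}\pi^{\bar w}\|\le2M$, Corollary 7 applied to $\pi^{\bar w}$ couples $\tilde X_3$ with a fresh $\bar X_3$ at mean square cost $Cn\zeta$. Otherwise the cost is at most $4n/\beta^2$, by (F2), and this case has probability at most $\zeta$. Since $X_3$ has coefficient $-\eta$, the total cost is at most $Cn\zeta\le C\eta^2$.

*Second bound.* Apply Lemma 2 with $X=\bar X_2$, $t=\beta^2$ and $B_t=\beta Z$. Then $\pi^{\bar w}$ has mean $a_t$ and covariance $A_t$. We make three replacements in $G$. Each changes its law by at most $C\ell^{3/2}\eta^3\sqrt n$ in $W_2$.

(i) Given $(\bar X_2,Z)$, replace $Z'-\eta\bar X_3$ by $N(-\eta a_t,\,I+\eta^2A_t)$. Here we use Lemma 3 with $p=C\eta^2\ell\|A_t\|$, and $\mathbb E\|A_t\|^3\le C$.

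(ii) Replace $a_t$ by $m+\beta\Sigma Z$ and $A_t$ by $\Sigma$. Here we use Lemma 2 and the inequality $\|(I+A)^{1/2}-(I+A')^{1/2}\|_F\le\|A-A'\|_F$ for $A,A'\succeq0$. The result has the law of

$$(I-\eta\beta\Sigma)Z-\eta m+\eta\Gamma+(Z'-2\eta\bar X_2),$$

where $\Gamma\sim N(0,\Sigma)$ and $Z,\Gamma,Z',\bar X_2$ are independent.

(iii) Replace the last bracket by $N(-2\eta m,\,I+4\eta^2\Sigma)$, using Lemma 3.

We arrive at a Gaussian with mean $-3\eta m$. Because $2\eta\beta=5\eta^2$, its covariance is

$$(I-\eta\beta\Sigma)^2+I+5\eta^2\Sigma=2I+\eta^2\beta^2\Sigma^2 .$$

Its distance from $\gamma_2$ is at most $C(\eta+\eta^4\sqrt n)$. Adding the independent vector $\bar X_1$ proves the claim. ∎

**Proposition 10.** *Let $\rho$ be the law after $K=\lceil2\ell/\eta\rceil$ rounds started at $0$. Then $W_2(\rho,\pi)\le Cn^{1/7}$, and $\rho$ is $CKJs$-subgaussian.*

*Proof.* Couple the current state $x$ optimally with $x^*\sim\pi$, and couple their rounds by Lemma 8. Conditionally on $(x,x^*)$, couple $Y^*$ optimally with $Y^\dagger\sim\pi*\gamma_2$.

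Put $\xi=Y^\dagger-Y^*$ and $\bar\xi=\mathbb E[\xi\mid x,x^*]$. Thus $\bar\xi$ is $m$ minus the mean of $\kappa(x^*)$. Lemma 9 gives

$$\mathbb E|\xi|^2\le C(\eta^2+\ell^3\eta^6n),\qquad \mathbb E|\bar\xi|^2\le C\eta^2.$$

By Young's inequality and Lemma 8,

$$\begin{aligned}\mathbb E|Y-Y^\dagger|^2&=\mathbb E\big[|d|^2-2\langle\delta,\bar\xi\rangle-2\langle d-\delta,\xi\rangle+|\xi|^2\big]\\&\le\mathbb E\Big[|d|^2+\frac\eta4|\delta|^2+\frac4\eta|\bar\xi|^2+\frac{|d-\delta|^2}{4J}+(4J+1)|\xi|^2\Big]\\&\le(1-\eta/2)\,\mathbb E|\delta|^2+C(\eta+\ell^5\eta^6n).\end{aligned}$$

In the last line the terms involving $D$ cancel.

A draw from $\pi_{Y^\dagger,2}$ has law $\pi$. By Lemma 1, the same bound holds for $W_2^2(\operatorname{law}(x^+),\pi)$. Iterating gives

$$W_2^2(\rho,\pi)\le Cne^{-\ell}+C(1+\ell^5\eta^5n)\le Cn^{2/7}.$$

For concentration, let $\varphi$ be 1-Lipschitz. A round consists of $O(J)$ draws, each conditionally $s$-subgaussian by (F2). By Lemma 1 and (8), the conditional expectation of $\varphi(x^+)$ just after any draw is 2-Lipschitz in that draw. The largest constant is $1+\eta/\beta$, for the draw $Z$. So the output of one round is $CJs$-subgaussian given its start.

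By Lemmas 8 and 1, the round kernel maps 1-Lipschitz functions to 1-Lipschitz functions. The subgaussian parameters therefore add over the $K$ rounds. ∎

It remains to convert this into a total variation bound, at a cost linear in the Wasserstein distance.

**Lemma 11.** *Suppose $W_2(\rho,\pi)\le W$ and $\rho$ is $\sigma^2$-subgaussian. For $k=\lceil C(W+\sigma\sqrt\ell+\ell)\rceil$, the law $\rho P^{2k}$ is within total variation distance $\varepsilon$ of $\pi$.*

*Proof.* For bounded $g$ we have the Harnack inequality

$$|P^kg(x)|^2\le P^k(g^2)(x')\,\exp\!\big(|x-x'|^2/(sk)\big). \tag{9}$$

We prove it by the coupling method of [ATW]. Run the chain from $x'$ with Gaussians $Z_j$. Run a second chain from $x$ with $Z_j+b_j$, where $b_j$ is determined by the past. Choose $b_j$ to reduce the distance between the chains by $|x-x'|/k$, or to zero if the distance is smaller. Couple the oracle calls by Lemma 1.

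The chains meet by step $k$, and $\sum_j|b_j|^2\le|x-x'|^2/(sk)$. Reweighting by

$$\exp\Big(-\sum_j\langle b_j,Z_j\rangle-\tfrac12\sum_j|b_j|^2\Big)$$

makes the second chain a $P$-chain. This weight has second moment at most $\exp(|x-x'|^2/(sk))$, so Cauchy–Schwarz gives (9).

Now fix a measurable set $\Omega$ and put $g=P^k(\mathbf 1_\Omega-\pi(\Omega))$. By (F3), $\int g^2d\pi\le4^{-k}$. Hence the set

$$\mathcal S=\{x':P^k(g^2)(x')\le4^{1-k}\}$$

has $\pi(\mathcal S)\ge3/4$. An optimal coupling and Markov's inequality give $\rho(\operatorname{dist}(\cdot,\mathcal S)\le2W)\ge1/2$.

By concentration, with $\rho$-probability at least $1-\varepsilon/2$,

$$\operatorname{dist}(x,\mathcal S)\le2W+C'\sigma\sqrt\ell<k.$$

For such $x$, (9) gives $|P^kg(x)|\le2^{1-k}e^{k/(2s)}\le\varepsilon/2$. Since $|P^kg|\le1$ everywhere, $|\rho P^{2k}(\Omega)-\pi(\Omega)|\le\varepsilon$. ∎

**Proof of Theorem 1.** Run $K$ rounds from $0$, and then $2k$ proximal steps as in Lemma 11. By Proposition 10, we may take $W=Cn^{1/7}$ and $\sigma=\tilde O(n^{1/14})$. The number of oracle calls is

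$$K(3J+1)+2k=\tilde O(n^{1/7}).$$

By Section 3, this yields a sample from $\mu$, within total variation $\varepsilon$, using $\tilde O(n^{15/7})$ queries. ∎
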